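\documentclass[preprint,10pt]{elsarticle}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Open Problem}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dens}{\overline{\operatorname{dens}}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{frontmatter}
\title{On Bourgain's polynomial ergodic theorem near $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
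\begin{abstract}
Ergodic averages along a polynomial converge almost everywhere for functions in $L^p$, $p>1$, and may diverge for functions in $L^1$. This paper shows that a fixed power of the logarithm is enough for convergence. For every polynomial with integer coefficients we establish (i) the dominated and the pointwise ergodic theorems in $L(\log L)^7$, (ii) a weak type inequality in the same class, and (iii) the bound $C(p-1)^{-8}$ for the norm of the maximal operator on $L^p$, $1<p\le2$. The proof applies a blockwise truncation to the residues of an integer modulo distinct primes, which have only limited independence.
\end{abstract}
\end{frontmatter}

\section{Introduction and Main Results}\label{sec.intro}

Let $T$ be an invertible measure preserving transformation of a probability space $(X,\mu)$, and let $P$ be a polynomial with integer coefficients. Put
\[
A_Nf=\frac1N\sum_{n=1}^N f\circ T^{P(n)},\qquad A^*f=\sup_{N\ge1}A_N|f|.
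\]
Every $A_N$ is a contraction of $L^1$, but almost everywhere convergence requires control of $A^*$. When $P$ is linear, Wiener's dominated ergodic theorem \cite{wiener} gives
\begin{equation}\label{dom}
\int A^*f\,d\mu\le C\left(1+\int|f|\log^{\kappa}(2+|f|)\,d\mu\right)
\end{equation}
with $\kappa=1$. The functions for which the right-hand side is finite form the class $L(\log L)^\kappa$. For higher degrees, the two basic results are the following.

\begin{theorem}[Bourgain \cite{bourgain}]\label{thm.B}
If $1<p\le\infty$ and $f\in L^p$, then $\|A^*f\|_p\le C(P,p)\|f\|_p$ and $A_Nf$ converges almost everywhere.
\end{theorem}

\begin{theorem}[Buczolich and Mauldin \cite{bm} for $d=2$, LaVictoire \cite{lav}]\label{thm.BM}
Let $P(n)=n^d$, $d\ge2$. In every nonatomic ergodic system there is $f\in L^1$ for which $A_Nf$ diverges on a set of positive measure.
\end{theorem}

This leaves the problem of what happens between $L^1$ and the spaces $L^p$, and first of all whether some class $L(\log L)^\kappa$ is good for convergence. Along the primes the answer is positive: Trojan \cite{trojan} proved convergence in $L(\log L)^2\log\log L$, and Lacey, Mousavi and Rahimi \cite{lmr} obtained sharper endpoint estimates. Recently, Mousavi \cite{mousavi} studied endpoint bounds and divergence along the squares of primes. Burstein, Catani and Krause \cite{bck} proved convergence in $L^1$ along random sequences of quadratic growth, so sparseness alone does not explain Theorem \ref{thm.BM}. To our knowledge, no class $L(\log L)^\kappa$ was known to be good for any polynomial of degree at least two, not even for $P(n)=n^2$.

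A function of height $h$ interacts with rational frequencies whose denominators are as large as a power of $h$. This causes two difficulties.
\begin{description}
\item[(i)] The common period of these frequencies is exponentially large in a power of $h$. At scales below the period there is no positive projection onto them, and the Hardy--Littlewood inequality does not apply.
\item[(ii)] A loss of only a power of $\log h$ calls for moments of order at least about $\log h$. High moments are available from Bourgain's argument \cite[Section 7]{bourgain} and from the Ionescu--Wainger theorem \cite{iw,mst,tao}. However, the constants that we can extract from those arguments grow faster than every power of the order.
\end{description}

Our argument shares some features with Rio's proof \cite{rio} of the strong law of large numbers, as developed by Th\`anh \cite{thanh} into a method for obtaining maximal inequalities from moment inequalities under limited independence. In our problem the variables with limited independence are the residues, modulo distinct prime powers, of an integer chosen from an interval.

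We use the following notation. The letter $C$ stands for a constant that may change from line to line; from Section \ref{sec.dom} onwards it may depend on $P$, but never on the dynamical system. We write $e(t)=\exp(2\pi it)$ and $\widehat\varphi(\xi)=\int\varphi(x)e(-\xi x)\,dx$, with a sum in place of the integral on $\Z$. For sets and functions on $\R$ or $\Z$, with Lebesgue or counting measure,
\[
\dens(E)=\limsup_{M\to\infty}\frac{|E\cap[-M,M]|}{2M},\qquad
\|u\|_*^2=\limsup_{M\to\infty}\frac1{2M}\int_{[-M,M]}|u|^2 .
\]
The large sieve \cite[Chapter 7]{ik} states that if $\Theta\subset\R/\Z$ is $\Delta^{-1}$-separated and $I$ is an interval of integers, then
\begin{equation}\label{ls}
\text{the matrix }\ (e(\theta n))_{n\in I,\,\theta\in\Theta}\ \text{ has operator norm at most }\ (|I|+\Delta)^{1/2}.
\end{equation}
Finally,
\[
\Phi(t)=t\log^7(2+t),\quad t\ge0.
\]

Our first main result shows that one power of the logarithm works for all polynomials.

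\begin{theorem}\label{thm.main}
Let $P$ be a polynomial with integer coefficients, of degree $d\ge2$. If $\int\Phi(|f|)\,d\mu<\infty$, then
\begin{equation}\label{main}
\int A^*f\,d\mu\le C(P)\left(1+\int\Phi(|f|)\,d\mu\right),
\end{equation}
and $A_Nf$ converges almost everywhere and in $L^1$.
\end{theorem}

The second result is homogeneous in the measure, and it quantifies Theorem \ref{thm.B}.

\begin{theorem}\label{thm.weak}
Let $P$ be as in Theorem \ref{thm.main}. For every measurable $f$, every $t>0$ and every $1<p\le2$,
\begin{equation}\label{weak}
\mu(A^*f>t)\le C(P)\int\Phi(|f|/t)\,d\mu\qquad\text{and}\qquad
\|A^*f\|_p\le\frac{C(P)}{(p-1)^8}\|f\|_p .
\end{equation}
\end{theorem}

\begin{remark}\label{rem.exp}
We do not claim that the exponent $7$ is optimal. Inequality \eqref{dom} cannot hold with $\kappa<1$. Indeed, for the shift on $\Z/M\Z$ and $f=M\1_{\{0\}}$ we have $A^*f(-P(n))\ge M/n$, so that $\int A^*f\,d\mu\ge c(P)\log M$ for large $M$.
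\end{remark}

Section \ref{sec.ineq} contains the two inequalities on which the paper rests. Theorems \ref{thm.main} and \ref{thm.weak} are proved in Sections \ref{sec.dom} and \ref{sec.weak}, respectively. Consequences and an open problem are given in Section \ref{sec.rem}, and three auxiliary proofs are collected in the Appendix.

\section{New tail inequalities under limited independence}\label{sec.ineq}

We first recall the scheme of \cite{rio,thanh}. A partial sum is telescoped along dyadic blocks, and each block receives a truncation level that depends on its size. Moment inequalities are applied only below these levels. What exceeds them is nonnegative and is paid for by a first moment. We use an analogous truncation in Theorem \ref{thm.tail}, where the blocks are sets of coordinates, and the telescoping in Theorem \ref{thm.multi}.

Let $s\ge2$ be an integer and $Q=2^s$. Let $\Omega=\prod_{i\in\I}\Omega_i$ with $|\I|\le Q$ and $|\Omega_i|\le Q$, and let $\PP$ be the uniform measure on $\Omega$. A real function on $\Omega$ has the Hoeffding decomposition $u=\sum_{S\subset\I}u_S$, where $u_S$ depends only on $x_S=(x_i)_{i\in S}$ and has mean zero in each of these variables. Its \emph{degree} is the largest $|S|$ with $u_S\ne0$. For disjoint $Z,S\subset\I$ put
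\[
u_{Z,S}=\sum_{U\subset Z}u_{U\cup S}.
\]
For fixed $x_Z$, the functions $u_{Z,S}$ are the Hoeffding components of $u$ in the remaining variables.

\textbf{Condition $(I_k)$.} A probability measure $\nu$ on $\Omega$ satisfies Condition $(I_k)$ if $\int v^2\,d\nu\le2\E v^2$ for every real function $v$ of degree at most $k$.

\begin{theorem}\label{thm.tail}
There is an absolute integer constant $C_0$ with the following property. Let $u$ have degree at most $5s$, and suppose that
\begin{equation}\label{local}
\sum_{S\subset\I\setminus Z}(2000s^5)^{|S|}\,\E\big(u_{Z,S}^2\mid x_Z\big)\le1
\quad\text{for all $x$ and all $Z$ with $|Z|\le s$}.
\end{equation}
If $\nu$ satisfies Condition $(I_k)$ with $k=C_0s^6$, then $\nu(|u|>4)\le6\cdot2^{-s}$.
\end{theorem}

The next theorem will be used to verify \eqref{local}.

\begin{theorem}\label{thm.multi}
Let $A\ge1$. Let $(N_j)$ be a finite sequence with $N_0\ge1$ and $2N_j\le N_{j+1}\le AN_j$. Let $\kappa_j\ge0$ be $C^2$ functions on $\R$, all with the same integral, such that
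\begin{equation}\label{bump}
\supp\kappa_j\subset[-AN_j,AN_j],\qquad |\kappa_j^{(i)}|\le AN_j^{-1-i}\quad(i=0,1,2).
\end{equation}
Let $R$ be a positive integer, let $\Theta\subset R^{-1}\Z/\Z$ be $N_0^{-1}$-separated, and let $g_j\ge0$ be functions on $\Z$ with $\sum_jg_j\le1$. Set
\[
c_\theta(x)=\sum_j\sum_{n\in\Z}\kappa_j(x-n)g_j(n)e(-\theta n),\qquad
c(x)=\Big(\sum_{\theta\in\Theta}|c_\theta(x)|^2\Big)^{1/2},\qquad \ell=\log\log(16R).
\]
Then $\|c\|_*\le C(A)\ell$, and $\dens\{x\in\R:c(x)>C(A)\ell t\}\le C2^{-t}$ for all $t\ge1$.
\end{theorem}

\begin{remark}
Conditional expectations of the kind used below govern the concentration inequalities of Kim and Vu \cite{kv} and of Gin\'e, Lata{\l}a and Zinn \cite{glz}. Fixing coordinates until a function becomes regular is also the principle of global hypercontractivity \cite{klm}, which Green and Sawhney \cite{gs} transferred to the integers. Transference of even moments to a product group appears in \cite{tao}. The sieve in Claim \ref{claim.sieve} is Razborov's construction \cite{razborov} for a theorem of Bazzi \cite{bazzi}. The $L^2$ part of Theorem \ref{thm.multi} is a dual form of Bourgain's multi-frequency lemma \cite[Section 4]{bourgain}, and the separation of small and large scales in its proof follows \cite{mt}. The point of Theorem \ref{thm.tail} is that the weights in \eqref{local} and the level $k$ are both polynomial in $s$.
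\end{remark}

\begin{proof}[Proof of Theorem \ref{thm.tail}]
Put $m=4s^2$ and $\tau=1/(5sm)$. For $|Z|\le s$ and $B\subset\I\setminus Z$, let
\[
V_{Z,B}=\sum_{B\subset S\subset\I\setminus Z}(4m)^{|S|}\,\E\big(u_{Z,S}^2\mid x_{Z\cup B}\big).
\]
This function depends only on $x_{Z\cup B}$ and vanishes if $|B|>5s$. By \eqref{local}, $V_{Z,\emptyset}\le1$. We truncate the block $B$ at the level $\tau^{|B|}$: call $B$ \emph{large over $Z$} at $x$ if $V_{Z,B}(x)>\tau^{|B|}$. Let $\G_Z$ be the set of points at which no block is large over $Z$.

\medskip\noindent\textbf{Step 1:} Show that
\begin{equation}\label{cover}
\nu\Big(\Omega\setminus\bigcup_{|Z|\le s}\G_Z\Big)\le2\cdot2^{-s}.
\end{equation}
We have $4m(1+2/\tau)\le1000s^5$. Markov's inequality and \eqref{local} therefore give, for $|Z|\le s$,
\begin{equation}\label{first}
\sum_{B\ne\emptyset}2^{|B|}\,\PP(B\text{ is large over }Z\mid x_Z)
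\le\sum_{S\ne\emptyset}\big(4m(1+2/\tau)\big)^{|S|}\,\E\big(u_{Z,S}^2\mid x_Z\big)\le\frac12.
\end{equation}
Suppose that $x$ lies in no $\G_Z$. Adjoining large blocks one after another, we obtain a chain $\emptyset=Z_0\subsetneq\dots\subsetneq Z_n$ such that $Z_i\setminus Z_{i-1}$ is large over $Z_{i-1}$ for each $i$, and $|Z_{n-1}|\le s<|Z_n|\le6s$. For a fixed chain this event depends on at most $6s$ coordinates, so its $\nu$-measure is at most twice its probability. By \eqref{first} and successive conditioning, the probabilities of the chains of length $n$, weighted by $2^{|Z_n|}$, sum to at most $2^{-n}$. Summing over $n\ge1$ proves \eqref{cover}.

\medskip\noindent\textbf{Step 2:} Show that, for $|Z|\le s$,
\begin{equation}\label{moment}
\E\big(u^m\1_{\G_Z}\big)\le2^m.
\end{equation}
Let $Y=\sum_{B\subset\I\setminus Z}Y_B$, where
\[
Y_B=\sum_{B\subset S\subset\I\setminus Z}(2m)^{|S|}\,\E\big(u_{Z,S}^2\mid x_{Z\cup B}\big).
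\]
Lemma \ref{lem.self}, applied for each value of $x_Z$, gives $\E(u^{2m}/Y^m)\le1$. By the Cauchy--Schwarz inequality it is enough to prove that $\E(Y^m\1_{\G_Z})\le3^m$.

For $U\subset\I\setminus Z$, let $\chi_U$ be the indicator that no subset of $U$ is large over $Z$. It depends only on $x_{Z\cup U}$, decreases as $U$ grows, and dominates $\1_{\G_Z}$. Conditioning on $x_{Z\cup U}$ replaces $B$ by $B\cap U$ in the conditional expectations that define $Y_B$, and each $S$ has $2^{|S|}$ subsets. Hence $\E(Y\mid x_{Z\cup U})\le\sum_{B\subset U}V_{Z,B}$. If $|U|\le5sm=1/\tau$, it follows that
\begin{equation}\label{cond}
\chi_U\,\E(Y\mid x_{Z\cup U})\le\chi_U(1+\tau)^{|U|}\le3\chi_U.
\end{equation}
Define $a_0=1$ and
\[
a_i=\sum_{B_1,\dots,B_i}\E\big(Y_{B_1}\cdots Y_{B_i}\,\chi_{B_1\cup\dots\cup B_i}\big).
\]
Only blocks of size at most $5s$ contribute. In $a_{i+1}$, bound the indicator by $\chi_U$ with $U=B_1\cup\dots\cup B_i$, sum over $B_{i+1}$, and use \eqref{cond}. This gives $a_{i+1}\le3a_i$ for $i<m$. Thus $\E(Y^m\1_{\G_Z})\le a_m\le3^m$.

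\medskip\noindent\textbf{Step 3:} Pass from $\PP$ to $\nu$. The indicator of $\G_Z$ may have high degree, and we replace it by a sieve weight. The following claim is proved in the Appendix.

\begin{claim}\label{claim.sieve}
Let $\mathcal B\subset\Omega$ be a union of events each of which depends on at most $6s$ coordinates. There is a real function $\psi$ of degree at most $Cs^6$ such that $\psi=1$ outside $\mathcal B$ and $\E(\psi^2\1_{\mathcal B})\le2^{-40s^4}$.
\end{claim}

Apply the claim to $\mathcal B=\Omega\setminus\G_Z$. By \eqref{local} with $Z=\emptyset$ we have $|u_S|\le Q^{|S|/2}$, so
\[
\|u\|_\infty\le(Q+1)^{5s}Q^{5s/2}\le2^{10s^2},\qquad \|u\|_\infty^m\le2^{40s^4}.
\]
The function $u^{m/2}\psi$ has degree at most $C_0s^6$ for a suitable $C_0$. Condition $(I_k)$ and \eqref{moment} yield
\[
\int_{\G_Z}u^m\,d\nu\le\int(u^{m/2}\psi)^2\,d\nu\le2\E(u^m\psi^2)\le2(2^m+1)\le4\cdot2^m.
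\]
Therefore $\nu(\G_Z\cap\{|u|>4\})\le4\cdot2^{-4s^2}$. There are at most $(Q+1)^s\le2^{2s^2}$ sets $Z$. Summing over them and adding \eqref{cover} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.multi}]
Constants in this proof may depend on $A$. We first show that, for finitely supported $g_j\ge0$ and $g=\sum_jg_j$,
\begin{equation}\label{L2}
\|c\|_{L^2(\R)}\le C\ell\,\|g\|_{\ell^2(\Z)}.
\end{equation}
By the triangle inequality, two ranges of scales can be treated separately.

\medskip\noindent\textit{Case 1: $N_j\ge R$.} For a residue $y$ modulo $R$, put
\[
b_y(x)=R\sum_j\sum_{n\equiv y\,(R)}\kappa_j(x-n)g_j(n).
\]
Bessel's inequality on $\Z/R\Z$ gives $c(x)^2\le R^{-1}\sum_yb_y(x)^2$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. For $f\ge0$ and $t\in[n,n+R]$ we have $\int\kappa_j(x-n)f(x)\,dx\le C\mathcal Mf(t)$. Hence
\[
\int b_yf\le C\sum_{n\equiv y\,(R)}g(n)\int_n^{n+R}\mathcal Mf
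\le C\Big(R\sum_{n\equiv y\,(R)}g(n)^2\Big)^{1/2}\|f\|_2 .
\]
By duality and summation over $y$, we get $\|c\|_2\le C\|g\|_2$.

\medskip\noindent\textit{Case 2: $N_j<R$.} These indices satisfy $j<2^v$ for an integer $v\le C\ell$. With $j_t=2^t\lfloor j/2^t\rfloor$, we telescope:
\[
\kappa_j=\kappa_0+\sum_{t=1}^v(\kappa_{j_{t-1}}-\kappa_{j_t}).
\]
Fix $t$. The nonzero differences at this level have the form $\phi_a=\kappa_{a2^t+2^{t-1}}-\kappa_{a2^t}$. Let $h_a$ be the sum of the $g_j$ for which $\phi_a$ occurs, so that $\sum_ah_a\le g$. The contribution of this level to $\widehat{c_\theta}(\xi)$ is $\sum_a\widehat{\phi_a}(\xi)\widehat{h_a}(\xi+\theta)$. Since the $\kappa_j$ have equal integrals, \eqref{bump} gives
\[
\sum_a|\widehat{\phi_a}(\xi)|\le\sum_j|\widehat\kappa_{j+1}(\xi)-\widehat\kappa_j(\xi)|
\le C\sum_j\min\{N_j|\xi|,(N_j|\xi|)^{-2}\}\le Cw(\xi),
\]
where $w(\xi)=(1+N_0|\xi|)^{-2}$. The squared modulus of the contribution is thus at most $Cw(\xi)\sum_a|\widehat{h_a}(\xi+\theta)|^2$. By separation, $\sum_{\theta\in\Theta+\Z}w(\xi-\theta)\le C$ for all $\xi$. Plancherel's theorem now bounds the squared $L^2(\R;\ell^2(\Theta))$ norm of this level by $C\sum_a\|h_a\|_2^2\le C\|g\|_2^2$. The term $\kappa_0$ is estimated in the same way. Adding the $v+1$ terms proves \eqref{L2}.

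\medskip
Now let $\sum_jg_j\le1$, and let $I\subset\R$ be an interval. On $I$, the part of the vector $(c_\theta)$ that comes from $N_j\le|I|$ involves only $C|I|$ integers $n$. By \eqref{L2}, its mean square on $I$ is at most $C\ell^2$. Taking $I=[-M,M]$ with $M\ge\max_jN_j$ proves the bound for $\|c\|_*$.

For each $j$, \eqref{ls} and \eqref{bump} give
\[
\sum_\theta\Big|\sum_n\kappa_j'(x-n)g_j(n)e(-\theta n)\Big|^2\le CN_j\sum_n\kappa_j'(x-n)^2\le CN_j^{-2}.
\]
So the part that comes from $N_j>|I|$ varies by at most $C$ on $I$. It follows that $c$ has BMO norm at most $C\ell$. Its mean on $[-M,M]$ is also at most $C\ell$ for large $M$, and the John--Nirenberg inequality \cite{jn} gives the tail bound.
\end{proof}

\section{The proof of the dominated and pointwise ergodic theorems}\label{sec.dom}

Replacing $(T,P)$ by $(T^{-1},-P)$ if necessary, we assume that the leading coefficient $a_d$ of $P$ is positive. Fix a smooth function $\eta\ge\1_{[1,2]}$ with compact support in $(1/2,4)$. For $j\ge j_0(P)$, define $K_j$ on $\Z$ and $\varphi_j$ on $\R$ by
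\[
K_j=2^{-j}\sum_n\eta(n/2^j)\,\1_{\{P(n)\}},\qquad
\int F(x)\varphi_j(x)\,dx=\int F(P(2^jt))\eta(t)\,dt .
\]
The polynomials $2^{-dj}P(2^jt)$ converge to $a_dt^d$, with all derivatives, on $[1/2,4]$. For large $j_0$, a change of variables therefore shows that the $\varphi_j$ are smooth and nonnegative, have equal integrals, and satisfy \eqref{bump} with $N_j=2^{dj}$ and $A=A(P)$.

For $\theta\in\mathbb Q/\Z$ with denominator $q$, and for a finite set $\Theta\subset\mathbb Q/\Z$, let
\[
\gamma(\theta)=\frac1q\sum_{n=1}^qe(-\theta P(n)),\qquad
K_j^\Theta(n)=\varphi_j(n)\sum_{\theta\in\Theta}\gamma(\theta)e(\theta n).
\]
Let $\mathcal R_\sigma$ be the set of $\theta$ with denominator at most $2^\sigma$. The facts that we need from the circle method are stated in Lemma \ref{lem.circle}, which also provides a constant $\delta=\delta(P)\in(0,1)$.

As in \cite[Section 7]{bourgain}, we estimate the sums that are dual to the maximal function.

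\begin{proposition}\label{prop.dual}
Let $g_j\ge0$, $j_0\le j\le j_1$, be functions on $\Z$ with $\sum_jg_j\le1$, and let $G=\sum_jK_j*g_j$. Then, with $C$ independent of $j_1$,
\[
\dens\{G>Cs^7\}\le C2^{-\delta s}\quad\text{for every integer }s\ge1.
\]
\end{proposition}

\begin{proof}
We may assume that $s$ is large in terms of $P$. Put
\[
Q=2^s,\qquad \Lambda=2000s^5,\qquad z=2d^2\Lambda,\qquad k=C_0s^6.
\]
For a prime $p\le Q$, let $q_p$ be the largest power of $p$ not exceeding $Q$. Let $\I$ be the set of primes in $(z,Q]$, and set
\[
R=\prod_{p\le Q}q_p,\qquad W_Z=\prod_{p\le z}q_p\prod_{p\in Z}q_p\quad(Z\subset\I),\qquad H=W_\emptyset Q^{2k}.
\]
For $\theta\in R^{-1}\Z/\Z$, let $\supp\theta$ be the set of primes of $\I$ that divide its denominator. Define
\[
\Theta=\{\theta\in R^{-1}\Z/\Z:\ |\supp\theta|\le5s\}.
\]
Then $\mathcal R_s\subset\Theta$. The denominators in $\Theta$, the cardinality $|\Theta|$ and the numbers $W_Z$ with $|Z|\le s$ are at most $2^{Cs^6}$, while $H\le2^{Cs^7}$. We can therefore choose an integer $j_*\le Cs^7$ such that
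\begin{equation}\label{jstar}
\Theta\subset\mathcal R_{\lfloor j_*/5\rfloor},\qquad
2^{dj_*}\ge Q^{10s}\max_{|Z|\le s}W_Z,\qquad 2^{dj_*}\ge|\Theta|H.
\end{equation}
Each $K_j$ is nonnegative with mass at most $C$, so the scales $j<j_*$ contribute at most $Cs^7$ to $G$. From now on $j\ge j_*$.

\medskip\noindent\textbf{Step 1:} Show that $G^\Theta=\sum_jK_j^\Theta*g_j$ satisfies
\begin{equation}\label{minor}
\dens\{|G-G^\Theta|>1\}\le C2^{-\delta s}.
\end{equation}
Let $\Theta_\sigma=\mathcal R_\sigma\setminus(\mathcal R_{\sigma-1}\cup\Theta)$. By \eqref{jstar} and Lemma \ref{lem.circle}(iii),
\[
K_j=K_j^\Theta+\sum_{s<\sigma\le j/5}K_j^{\Theta_\sigma}+\Delta_j,\qquad\|\widehat{\Delta_j}\|_\infty\le C2^{-\delta j}.
\]
Since $\Delta_j$ has finite support, Plancherel's theorem gives $\|\Delta_j*g_j\|_*\le C2^{-\delta j}$. For fixed $\sigma$, write
\[
G_\sigma(x):=\sum_{j\ge5\sigma}K_j^{\Theta_\sigma}*g_j(x)=\sum_{\theta\in\Theta_\sigma}\gamma(\theta)c_\theta(x)e(\theta x),
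\]
where $c_\theta$ and $c$ are as in Theorem \ref{thm.multi}, with the kernels $\varphi_j$, $j\ge\max\{j_*,5\sigma\}$. The set $\Theta_\sigma$ is $4^{-\sigma}$-separated, and its denominators divide $(2^\sigma)!$. Hence $\|c\|_*\le C\sigma$.

Partition $\R$ into intervals of length $4^\sigma$. On each of them, replace $c_\theta(x)$ by its value at a point of the closure where $c$ is smallest. Since $|c_\theta'|\le C2^{-10\sigma}$ and $|\Theta_\sigma|\le4^\sigma$, this changes $G_\sigma$ by at most $C2^{-6\sigma}$. By \eqref{ls} and Lemma \ref{lem.circle}(i), we conclude that $\|G_\sigma\|_*\le C\sigma2^{-\delta\sigma}$. Summation gives $\|G-G^\Theta\|_*\le Cs2^{-\delta s}$, and Chebyshev's inequality proves \eqref{minor}.

\medskip\noindent\textbf{Step 2:} Bound the coefficients on progressions. For $|Z|\le s$, let $\Theta^Z$ consist of those $\beta\in\Theta$ whose denominator is coprime to $W_Z$. For $x\in\R$ and a residue $y$ modulo $W_Z$, put
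\[
c_\beta^{Z,y}(x)=W_Z\sum_j\sum_{n\equiv y\,(W_Z)}\varphi_j(x-n)g_j(n)e(-\beta n).
\]
Substitute $n=y+W_Zn'$ and $x=y+W_Zx'$. Up to unimodular factors, we obtain the sums of Theorem \ref{thm.multi} with kernels $W_Z\varphi_j(W_Z\,\cdot)$, scales $2^{dj}/W_Z$ and frequencies $W_Z\beta$. For $\beta\in\Theta^Z$ these frequencies are distinct and have denominators at most $Q^{5s}$, so \eqref{jstar} gives the required separation. Moreover, $\log\log(16R)\le Cs$.

There are at most $2^{Cs^6}$ pairs $(Z,y)$. We apply Theorem \ref{thm.multi} to each of them with $t$ a large multiple of $s^6$. This gives a number $L\le Cs^7$ such that
\begin{equation}\label{good}
\sum_{\beta\in\Theta^Z}|c_\beta^{Z,y}(x_0)|^2\le L^2\quad\text{for all $|Z|\le s$ and all $y$},
\end{equation}
for every $x_0\in\R$ outside a set of upper density at most $2^{-s}$.

Partition $\R$ into the intervals $[aH,(a+1)H)$, $a\in\Z$. The integers in those intervals which contain no point satisfying \eqref{good} have upper density at most $2^{-s}$. Fix one of the other intervals $I$, and a point $x_0\in I$ satisfying \eqref{good}. For every rational $\theta$, put
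\[
c_\theta=\sum_j\sum_n\varphi_j(x_0-n)g_j(n)e(-\theta n),\qquad\text{and let}\qquad
u(x)=\sum_{\theta\in\Theta}\gamma(\theta)c_\theta e(\theta x).
\]
The function $u$ is real and has period $R$. As a function of $x_0$, each $c_\theta$ has derivative at most $C2^{-dj_*}$. Thus \eqref{jstar} gives
\begin{equation}\label{freeze}
|G^\Theta(x)-u(x)|\le C,\qquad x\in I\cap\Z.
\end{equation}

\medskip\noindent\textbf{Step 3:} Verify \eqref{local}. Fix a residue class modulo $W_\emptyset$. By the Chinese remainder theorem, the restriction of $u$ to this class is a function on $\Omega=\prod_{p\in\I}\Z/q_p\Z$. Its component $u_S$ collects the frequencies with $\supp\theta=S$, so it has degree at most $5s$.

For $|Z|\le s$ and $\beta\in\Theta^Z$, let
\[
b_\beta^Z(x)=\sum_{\alpha\in W_Z^{-1}\Z/\Z}\gamma(\alpha)c_{\alpha+\beta}\,e(\alpha x)
=\frac1{W_Z}\sum_{n=1}^{W_Z}c_\beta^{Z,\,x-P(n)}(x_0).
\]
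The second equality follows by inserting the definition of $\gamma(\alpha)$ and summing over $\alpha$. As the right-hand side is an average, \eqref{good} implies
\begin{equation}\label{bZ}
\sum_{\beta\in\Theta^Z}|b_\beta^Z(x)|^2\le L^2\quad\text{for all }x.
\end{equation}
For $\alpha$ and $\beta$ as above we have $\gamma(\alpha+\beta)=\gamma(\alpha)\gamma(\beta)$. Hence
\[
u_{Z,S}(x)=\sum_{\beta\in\Theta^Z,\ \supp\beta=S}\gamma(\beta)\,\widetilde b_\beta(x)\,e(\beta x),
\]
where $\widetilde b_\beta$ is the part of the sum defining $b_\beta^Z$ in which $|\supp\alpha|\le5s-|S|$.

If $|S|\le4s$, the restriction is void and $\widetilde b_\beta=b_\beta^Z$. In general, the terms with $\supp\alpha=B$ add up to $\sum_{U\subset B}(-1)^{|B\setminus U|}b_\beta^U$. It follows that $|\widetilde b_\beta|\le2^s\sum_{U\subset Z}|b_\beta^U|$, and \eqref{bZ} gives $\sum_\beta|\widetilde b_\beta|^2\le16^sL^2$.

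By Lemma \ref{lem.circle}(ii) and the choice of $z$, we have $|\gamma(\beta)|^2\le(2\Lambda)^{-|\supp\beta|}$ on $\Theta^Z$. Parseval's identity in the coordinates outside $Z$ now yields
\[
\sum_{S\subset\I\setminus Z}\Lambda^{|S|}\,\E\big(u_{Z,S}^2\mid x_Z\big)
\le\sum_{\beta\in\Theta^Z}2^{-|\supp\beta|}|\widetilde b_\beta(x)|^2\le L^2+2^{-4s}16^sL^2=2L^2.
\]
Thus $u/(2L)$ satisfies \eqref{local}.

\medskip\noindent\textbf{Step 4:} Apply Theorem \ref{thm.tail}. The chosen class modulo $W_\emptyset$ meets $I$ in a progression with $Q^{2k}$ terms. Let $\nu$ be the image in $\Omega$ of the uniform measure on this progression. A function of degree at most $k$ on $\Omega$ has frequencies with denominators at most $Q^k$ and coprime to $W_\emptyset$. After multiplication by $W_\emptyset$, these frequencies are $Q^{-2k}$-separated. So \eqref{ls} shows that $\nu$ satisfies Condition $(I_k)$.

By Theorem \ref{thm.tail}, $|u|\le8L$ on all but a proportion $6\cdot2^{-s}$ of the progression. This holds for every class modulo $W_\emptyset$. Together with \eqref{freeze}, it gives $\dens\{|G^\Theta|>Cs^7\}\le7\cdot2^{-s}$. Adding \eqref{minor} proves the proposition.
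\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
For $f\ge0$, write $\mathcal K_jf=\sum_nK_j(n)f\circ T^n$. Splitting $[1,N]$ into dyadic intervals gives
\[
A^*f\le\sum_{1\le n<2^{j_0}}f\circ T^{P(n)}+2\sup_{j\ge j_0}\mathcal K_jf.
\]
By monotone convergence, it suffices to estimate the integral of $\max_{j_0\le j\le j_1}\mathcal K_jf$ uniformly in $j_1$. Partition $X$ into measurable sets $F_j$ on which the maximum is attained at $j$. Then
\[
\int\max_j\mathcal K_jf\,d\mu=\int f\,\Gamma\,d\mu,\qquad\text{where}\quad
\Gamma=\sum_j\sum_nK_j(n)\,\1_{F_j}\circ T^{-n}.
\]
For each $\omega\in X$, the sequence $x\mapsto\Gamma(T^x\omega)$ has the form considered in Proposition \ref{prop.dual}, with $g_j(x)=\1_{F_j}(T^x\omega)$. The invariance of $\mu$ and the reverse Fatou lemma give $\mu(\Gamma>Cs^7)\le C2^{-\delta s}$ for all $s\ge1$. Hence $\int\exp(2\varepsilon\Gamma^{1/7})\,d\mu\le C$ for some $\varepsilon=\varepsilon(P)>0$. According to whether or not $\varepsilon\Gamma^{1/7}\le\log(2+f)$, we find that
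\[
f\,\Gamma\le\varepsilon^{-7}\Phi(f)+\Gamma\exp(\varepsilon\Gamma^{1/7}).
\]
Integration proves \eqref{main}.

Now let $\int\Phi(|f|)\,d\mu<\infty$, and put $f_t=f\1_{\{|f|>t\}}$. Applying \eqref{main} to $\lambda f_t$ shows that $\limsup_{t\to\infty}\int A^*f_t\,d\mu\le C/\lambda$ for every $\lambda>0$. Thus $\int A^*f_t\,d\mu\to0$. The averages of the bounded function $f-f_t$ converge almost everywhere by Theorem \ref{thm.B}, so
\[
\limsup_{N,N'\to\infty}|A_Nf-A_{N'}f|\le2A^*f_t\quad\text{almost everywhere}.
\]
Letting $t\to\infty$ proves almost everywhere convergence. Convergence in $L^1$ follows because $A^*f$ is integrable.
\end{proof}

\section{The proof of the weak type and $L^p$ inequalities}\label{sec.weak}

We pass to a product system, a variant of the device of Sawyer \cite{sawyer}.

\begin{proof}[Proof of Theorem \ref{thm.weak}]
By scaling, assume that $t=1$ and $f\ge0$. Let $C_1$ be the constant in \eqref{main}, let $\lambda=4C_1$, and put
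\[
\varepsilon=\int\Phi(\lambda f)\,d\mu\le C\int\Phi(f)\,d\mu.
\]
We may assume that $0<\varepsilon<1$. Let $n=\lfloor1/\varepsilon\rfloor$, and consider $T\times\dots\times T$ on $(X^n,\mu^n)$. The function $F(\omega_1,\dots,\omega_n)=\lambda\max_if(\omega_i)$ satisfies $\int\Phi(F)\,d\mu^n\le1$. By \eqref{main} and Markov's inequality, $\mu^n(A^*F>\lambda)\le1/2$. Since $A^*F\ge\lambda\max_iA^*f(\omega_i)$, this means that
\[
\big(1-\mu(A^*f>1)\big)^n\ge1/2.
\]
Therefore $\mu(A^*f>1)\le1/n\le2\varepsilon$, which proves the first inequality in \eqref{weak}.

Next, $A^*f\le t+A^*(f\1_{\{f>t\}})$, so $\mu(A^*f>2t)\le C\int_{\{f>t\}}\Phi(f/t)\,d\mu$. Multiply by $t^{p-1}$, integrate over $t>0$, and substitute $v=f/t$. We obtain
\[
\|A^*f\|_p^p\le C\|f\|_p^p\int_1^\infty v^{-p}\log^7(2+v)\,dv\le\frac C{(p-1)^8}\|f\|_p^p,
\]
and the second inequality follows.
\end{proof}

\section{Some corollaries and further remarks}\label{sec.rem}

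\subsection{The integers and the circle}

\begin{corollary}
Let $P$ be as in Theorem \ref{thm.main}. The inequalities \eqref{weak} hold for the shift on $\Z$ with counting measure. In particular, for finite $E\subset\Z$ and $h\ge1$,
\[
\Big|\Big\{x\in\Z:\ \sup_N\frac1N\sum_{n=1}^N\1_E(x+P(n))>\frac1h\Big\}\Big|\le C(P)\,h\log^7(2+h)\,|E|.
\]
\end{corollary}

\begin{proof}
For finitely supported $f$ and finitely many $N$, apply Theorem \ref{thm.weak} on $\Z/M\Z$ with $M$ large, and cancel the normalization of the measure. Then use monotone convergence.
\end{proof}

\begin{corollary}
Let $P$ be as in Theorem \ref{thm.main}, let $\alpha$ be irrational, and let $f\in L(\log L)^7(\R/\Z)$. Then $N^{-1}\sum_{n\le N}f(x+P(n)\alpha)\to\int_0^1f$ for almost every $x$.
\end{corollary}

\begin{proof}
The limit exists by Theorem \ref{thm.main}. By Weyl's equidistribution theorem and the density of trigonometric polynomials, the limit in $L^1$ is $\int_0^1f$.
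\end{proof}

\subsection{Further remarks on the exponent}

The exponent $7$ enters twice. It counts the scales below $j_*$, which are estimated by their mass alone, and it bounds the level $L$ in Step 2 of Proposition \ref{prop.dual}. It does not depend on $d$ because the bound in Lemma \ref{lem.circle}(ii) has the same power of $p$ for every degree. By Theorem \ref{thm.main} and Remark \ref{rem.exp}, the infimum of the exponents for which \eqref{dom} holds lies in $[1,7]$.

\begin{problem}
Determine this infimum. In particular, do the averages along the squares converge almost everywhere for every $f\in L\log L$?
\end{problem}

\appendix
\section{}
\renewcommand{\thesection}{\Alph{section}}

We prove two lemmas used above, and then Claim \ref{claim.sieve}.

\begin{lemma}\label{lem.self}
Let $u=\sum_Su_S$ be the Hoeffding decomposition of a real function on a finite product probability space, and let $m\ge1$ be an integer. Put
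\[
Y=\sum_S(2m)^{|S|}\sum_{B\subset S}\E(u_S^2\mid x_B).
\]
Then $u=0$ wherever $Y=0$, and $\E(u^{2m}/Y^m)\le1$ with the convention $0/0=0$.
\end{lemma}

\begin{proof}
The first assertion follows from $Y\ge\sum_Su_S^2$. Let $x'$ be an independent copy of $x$, and let $\E'$ denote expectation over $x'$. Let $x^U$ be obtained from $x$ by using the coordinates of $x'$ on $U$. Put
\[
a_S=\sum_{U\subset S}(-1)^{|U|}u_S(x^U),\qquad\widetilde u=\sum_Sa_S,\qquad\widetilde Y=\sum_S(2m)^{|S|}a_S^2.
\]
Exchanging $x_i$ and $x_i'$ preserves the joint law. It changes the sign of $a_S$ when $i\in S$, and fixes $a_S$ otherwise. For independent random signs $\epsilon_i$, Bonami's inequality \cite[Chapter 9]{odonnell} gives
\[
\E_\epsilon\Big(\sum_Sa_S\prod_{i\in S}\epsilon_i\Big)^{2m}\le\Big(\sum_S(2m-1)^{|S|}a_S^2\Big)^m\le\widetilde Y^m.
\]
Averaging over the exchanges, we get $\E\E'(\widetilde u^{2m}/\widetilde Y^m)\le1$.

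Since $u_S$ has mean zero in each variable, the terms of $a_S$ are orthogonal under $\E'$, and those with $U\ne\emptyset$ have mean zero. Hence $\E'\widetilde u=u$ and $\E'\widetilde Y=Y$. The Cauchy--Schwarz inequality gives $u^2\le Y\,\E'(\widetilde u^2/\widetilde Y)$. By Jensen's inequality, $u^{2m}/Y^m\le\E'(\widetilde u^{2m}/\widetilde Y^m)$, and the lemma follows.
\end{proof}

The next lemma is standard; compare \cite{bourgain}. We include a proof for our smooth weights.

\begin{lemma}\label{lem.circle}
In the notation of Section \ref{sec.dom}, there is $\delta\in(0,1)$ such that the following hold, where $q$ is the denominator of $\theta$.
\begin{description}
\item[(i)] $|\gamma(\theta)|\le Cq^{-\delta}$.
\item[(ii)] If $\alpha$ and $\beta$ have coprime denominators, then $\gamma(\alpha+\beta)=\gamma(\alpha)\gamma(\beta)$. If all prime factors of $q$ exceed $da_d$, then $|\gamma(\theta)|^2\le\prod_{p\mid q}(d^2/p)$.
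\item[(iii)] For $j\ge j_0$, the Fourier transform of $K_j-K_j^{\mathcal R_{\lfloor j/5\rfloor}}$ is bounded by $C2^{-\delta j}$.
\end{description}
\end{lemma}

\begin{proof}
We use Weyl's inequality \cite[Lemma 2.4]{vaughan}: if a real polynomial $F$ of degree $d$ has its leading coefficient within $r^{-2}$ of a reduced fraction with denominator $r$, then
\begin{equation}\label{weyl}
\Big|\sum_{n\le N}e(F(n))\Big|\le C(d,\varepsilon)N^{1+\varepsilon}\big(r^{-1}+N^{-1}+rN^{-d}\big)^{2^{1-d}}.
\end{equation}
Part (i) is the case $N=q$, where $q/a_d\le r\le q$.

The product formula in (ii) is the Chinese remainder theorem. It reduces the inequality to $q=p^v$. If $v=1$, Weil's bound \cite[Chapter 11]{ik} gives $|\gamma(\theta)|\le(d-1)p^{-1/2}$. If $v\ge2$, then $P(n+p^{v-1}t)\equiv P(n)+p^{v-1}tP'(n)$ modulo $p^v$. Summation over $t$ leaves only those $n$ with $p\mid P'(n)$, so $|\gamma(\theta)|\le(d-1)/p$.

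For (iii), put $N=2^j$. By Poisson summation, the Fourier transform of $K_j^{\mathcal R_{\lfloor j/5\rfloor}}$ at $\xi$ is $\sum_\theta\gamma(\theta)\widehat{\varphi_j}(\xi-\theta)$, where $\theta$ runs over the rational numbers with denominator at most $2^{\lfloor j/5\rfloor}$. These numbers are $N^{-2/5}$-separated, and $|\widehat{\varphi_j}(\beta)|\le C(1+N^d|\beta|)^{-2}$. Let $\theta$ be one nearest to $\xi$, and put $\beta=\xi-\theta$. All the other terms together contribute $O(1/N)$.

Suppose that $|\beta|\le N^{1/5-d}$. Then $t\mapsto\eta(t/N)e(-\beta P(t))$ has total variation $O(N^{1/5})$. Splitting $n$ into residue classes modulo the denominator of $\theta$, and comparing sums with integrals, we obtain
\[
\widehat{K_j}(\xi)=\gamma(\theta)\widehat{\varphi_j}(\beta)+O(N^{-3/5}).
\]

Suppose that $|\beta|>N^{1/5-d}$. Then $\widehat{\varphi_j}(\beta)=O(N^{-2/5})$. Dirichlet's theorem gives a reduced fraction $a/r$ with $r\le N^{d-1/5}$ and $|a_d\xi-a/r|\le r^{-1}N^{1/5-d}$. The number $a/(a_dr)$ is closer to $\xi$ than $\theta$ is, so $a_dr>2^{\lfloor j/5\rfloor}$. Now \eqref{weyl} and partial summation give $\widehat{K_j}(\xi)=O(N^{-\delta})$ for small $\delta$.
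\end{proof}

\begin{proof}[Proof of Claim \ref{claim.sieve}]
We use the following result of Linial, Mansour and Nisan \cite{lmn}; see \cite[Section 4.4]{odonnell}. If a subset of a discrete cube $\{0,1\}^n$ is a union of subcubes of codimension at most $w$, and $0<\varepsilon\le1/2$, then its indicator is within mean square error $\varepsilon$ of a polynomial of degree at most $Cw\log(1/\varepsilon)$.

We first transfer this statement to $\Omega$. Choose maps $\pi_i:\{0,1\}^{2s+2}\to\Omega_i$ whose fibres differ in size by at most one, and let $\pi$ be their product. The image of the uniform measure under $\pi$ has density at least $(1-1/(4Q))^Q\ge3/4$ with respect to $\PP$.

Call a subset of $\Omega$ a cylinder if it is defined by prescribing at most $6s$ coordinates. If $\mathcal B'$ is a union of cylinders, then $\pi^{-1}(\mathcal B')$ is a union of subcubes of codimension at most $6s(2s+2)$. Let $F$ be an approximating polynomial for its indicator, and let $f$ be the conditional expectation of $F$ given $\pi$. The conditional expectation of a monomial depends only on the coordinates of $\Omega$ whose bits occur in it. Consequently,
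\begin{equation}\label{approx}
\deg f\le Cs^2\log(1/\varepsilon),\qquad\E(f-\1_{\mathcal B'})^2\le2\varepsilon.
\end{equation}

Write $\mathcal B$ as a union of distinct cylinders $\mathcal C_1,\dots,\mathcal C_n$. Here $n\le(Q^2+1)^{6s}\le2^{18s^2}$. With $\mathcal B_i=\bigcup_{i'<i}\mathcal C_{i'}$, we have $\1_{\mathcal B}=\sum_i\1_{\mathcal C_i}(1-\1_{\mathcal B_i})$. By \eqref{approx}, there are functions $f_i$ of degree at most $Cs^6$ with $\|f_i-\1_{\mathcal B_i}\|_2\le2^{-20s^4}/n$. Set
\[
\psi=1-\sum_i\1_{\mathcal C_i}(1-f_i).
\]
This function has degree at most $Cs^6$ and equals $1$ outside $\mathcal B$. Finally,
\[
\psi\1_{\mathcal B}=\psi-\1_{\Omega\setminus\mathcal B}=\sum_i\1_{\mathcal C_i}(f_i-\1_{\mathcal B_i}),
\]
so $\|\psi\1_{\mathcal B}\|_2\le2^{-20s^4}$, as required.
\end{proof}

\end{document}
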